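# Ratner's theorems over local fields of large positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the measure classification, orbit closure and equidistribution theorems for unipotent flows in $\mathrm{GL}_n(k)$, where $k$ is a local field whose characteristic exceeds an explicit number $p_0(n)<n^5/6$. The first theorem holds for every discrete subgroup, and the other two for arithmetic quotients. No invariance under a diagonalizable element is assumed, and the acting group need not be horospherical.

## 1. Introduction

Let $k$ be a local field of characteristic $p>0$, with valuation ring $\mathfrak o$ and uniformizer $\pi$. Let $n\ge2$. For $p\geq n$, the exponential is a bijection from nilpotent to unipotent $n\times n$ matrices. We use three terms.

- A *unipotent flow* is a group $\{\exp tX:t\in k\}$ with $X$ nilpotent.
- An *exponential group* is a group $\exp\mathfrak v$, where $\mathfrak v$ is a $k$-Lie algebra of nilpotent matrices.
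- A closed subgroup of $\mathrm{GL}_n(k)$ is *generated by flows* if the unipotent flows in it generate a dense subgroup.

### Earlier work

In characteristic zero, Ratner [R1–R3] proved that ergodic measures and orbit closures for such groups are homogeneous, and that unipotent orbits equidistribute. Margulis and Tomanov [MT] independently treated products of real and $p$-adic groups. In positive characteristic the following cases were known.

- Mohammadi [M1] proved for odd $p$ that *bounded* orbits of a ternary orthogonal group on the space of lattices are closed. He deduced an analogue of the Oppenheim conjecture.
- Mohammadi [M2] classified measures for horospherical groups. Einsiedler and Mohammadi [EM] classified joinings of maximal horospherical actions and the corresponding orbit closures.
- Einsiedler and Ghosh [EG] classified measures invariant under semisimple groups when $p$ is large.
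- Mohammadi and Salehi Golsefidy [MS] removed that restriction on $p$. More generally, they classified measures that are ergodic under a horospherical subgroup $U$ of an almost simple subgroup and also invariant under a torus expanding $U$.

The authors of [MS] suggested that the strategy of [MT] might extend to unipotent groups when $p$ is large. To my knowledge, no such theorem has been proved in any positive characteristic. The recent paper [HS] records the orbit closure theorem as unavailable over function fields.

### Results

Put
$$D=(n-1)\Big(1+\frac{n^3-n}{6}\Big),\qquad p_0(n)=(n-1)D .$$
Thus $p_0(2)=2$, $p_0(3)=20$ and $n\le p_0(n)<n^5/6$. **We assume throughout that $p>p_0(n)$.**

Let $\Gamma\subset \mathrm{GL}_n(k)$ be discrete, and let $H$ be a subgroup of a Zariski closed group $J$. We write $\Sigma(H,J)$ for the closure of $L\cdot(J\cap\Gamma)$, where $L$ is the normal subgroup of $J$ generated by $H$.

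**Theorem A (measure classification).** *Let $\Gamma\subset\mathrm{GL}_n(k)$ be any discrete subgroup and let $H$ be generated by flows. Every $H$-invariant ergodic probability measure $\mu$ on $\mathrm{GL}_n(k)/\Gamma$ is homogeneous.*

*More precisely, there are $h\in\mathrm{GL}_n(k)$ and a Zariski closed, Zariski connected group $J\supset h^{-1}Hh$ such that $J\cap\Gamma$ is Zariski dense in $J$, and $h^{-1}\mu$ is the $\Sigma$-invariant probability measure on $\Sigma\Gamma/\Gamma$ for $\Sigma=\Sigma(h^{-1}Hh,J)$.*

This covers $G/\Gamma$ for every closed subgroup $G\subset\mathrm{GL}_n(k)$ containing $H$ and $\Gamma$.

Now let $k$ be the completion of a global function field $K$ at a place. Let $\mathcal O\subset K$ be the ring of functions regular away from that place, and let $\Gamma$ have finite index in $\mathrm{SL}_n(\mathcal O)$. Let $H$ be generated by flows and let $x=g\Gamma\in\mathrm{SL}_n(k)/\Gamma$. Let $J$ be the group of $k$-points of the smallest closed $K$-subgroup scheme of $\mathrm{SL}_n$ containing $g^{-1}Hg$, and put $\Sigma=\Sigma(g^{-1}Hg,J)$.

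**Theorem B (orbit closures).** *We have $\overline{Hx}=g\Sigma\Gamma/\Gamma$, and this set carries a $g\Sigma g^{-1}$-invariant probability measure $m_x$. The group $J$ is Zariski connected and $J\cap\Gamma$ is Zariski dense in it.*

**Theorem C (equidistribution).** *Suppose $H=\exp\mathfrak u$ is exponential. Let $B_0\subset B_1\subset\cdots$ be subgroups exhausting $H$, such that each $\log B_m$ is an $\mathfrak o$-lattice in $\mathfrak u$ and the indices $[B_{m+1}:B_m]$ are bounded. Then the uniform probability measures on $B_mx$ converge to $m_x$.*

For a single flow one may take $B_m=\{\exp tX:t\in\pi^{-m}\mathfrak o\}$.

**Corollary D.** *Let $\mathbf q$ be a nondegenerate isotropic quadratic form over $k$ in $n\ge3$ variables, not proportional to a form over $K$. Then $\mathrm{SO}(\mathbf q)\Gamma$ is dense in $\mathrm{SL}_n(k)$, and the values of $\mathbf q$ at primitive vectors of $\mathcal O^n$ are dense in $k$.*

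Two parts of the general problem are not settled here: small $p$, and Frobenius-twisted groups such as $\{\exp(tX+t^pY)\}$. In particular, for $n=3$ we need $p\ge23$, so the theorem of [M1] is not superseded at smaller primes.

### Method

The overall plan is that of [MT]: Ratner's polynomial drift produces a hyperbolic element preserving $\mu$, and an entropy argument follows. Section 7 adapts the linearization of Dani and Margulis [DM]. Two obstacles in characteristic $p$ require changes.

First, a polynomial curve can generate a non-algebraic group. We measure the drift in the flag of iterated kernels of the acting Lie algebra, using a cross-section of degree at most $D$. This gives the explicit bound on $p$.

Second, however large $p$ is, closed subgroups need not be analytic groups. Dividing by a normal subgroup therefore takes us out of the class of discrete quotients. We prove the main invariance statement, Theorem 8, for non-discrete $\Gamma$ as well, using a finite entropy count that does not require discreteness.

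## 2. Preliminaries

Topological terms refer to the locally compact topology unless we say "Zariski". An *algebraic group* is a Zariski closed subgroup of $\mathrm{GL}_n(k)$. It is the group of $k$-points of a smooth $k$-group, to which "connected" and "Lie algebra" refer. Proper Zariski closed subsets of a connected algebraic group are Haar null.

Representations are rational. We use Chevalley's theorem that an algebraic group is the stabilizer of a line in a representation of $\mathrm{GL}_n$, and Kolchin's theorem that a group of unipotent matrices is triangularizable. A matrix is unipotent exactly when its order is a power of $p$.

### Frames

A *frame* consists of a decomposition $k^n=E_1\oplus\dots\oplus E_r$, integers $w_1>\dots>w_r$, and a basis adapted to the decomposition. Norms are sup norms in this basis. Let $\lambda(\tau)$ act on $E_j$ by $\tau^{w_j}$, and put $a=\lambda(\pi^{-1})$.

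Let $M$, $N$, $N^-$ be the block diagonal, block upper unipotent and block lower unipotent groups, and put $P=MN$. Conjugation by $a$ expands $N$ and contracts $N^-$. A $\lambda$-invariant subspace $\mathfrak g\subset\mathfrak{gl}_n$ splits as $\mathfrak g^-\oplus\mathfrak g^0\oplus\mathfrak g^+$ according to the signs of the weights.

Suppose an algebraic group $G$ with Lie algebra $\mathfrak g$ contains $\lambda(k^\times)$. By [CGP, Prop. 2.1.8]:

**(F)** The groups $G\cap N^-$, $G\cap M$, $G\cap N$ have Lie algebras $\mathfrak g^-,\mathfrak g^0,\mathfrak g^+$. The first and last are connected, and the middle one is connected if $G$ is. Multiplication identifies their product with a Zariski open subset of $G$.

Let $s\in\mathrm{GL}_n(k)$. After replacing $s$ by a positive power, the absolute values of its eigenvalues lie in $|k^\times|$. The decomposition of $k^n$ by these absolute values is defined over $k$. It gives the *frame of $s$*, in which
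$$s=ac,\qquad c\in M\cap\mathrm{GL}_n(\mathfrak o).$$
There are integers $m\to\infty$ with $c^m\to1$.

In any representation, the weight decomposition for $\lambda$ is the decomposition by absolute values of the eigenvalues of $s$. So $s$-invariant subspaces are $\lambda$-invariant. By Chevalley's theorem, every algebraic group containing $s$ contains $\lambda(k^\times)$.

### Four lemmas

For a group $A$ of unipotent matrices, let $\mathfrak e(A)$ be the set of nilpotent $X$ with $\exp(kX)\subset A$.

**Lemma 1.** *The set $\log A$ is closed under sums and brackets, and $\mathfrak e(A)$ is a $k$-Lie algebra. If $z:k\to\log A$ is a polynomial of degree less than $p$ with $z(0)=0$, then $z(k)\subset\mathfrak e(A)$.*

*Proof.* The unitriangular group has nilpotency class less than $p$. Under the Lazard correspondence [La], its subgroups correspond to Lie subrings. This gives the first assertion. The largest $k$-subspace of the Lie ring $\log A$ is $\mathfrak e(A)$, and it is closed under brackets.

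Suppose a polynomial of degree less than $p$ maps $\mathbb F_p$ into the $\mathbb F_p$-space $\log A$. By Vandermonde's formula, its coefficients lie in $\log A$. Write $z(t)=\sum_{j\ge1}t^jX_j$. Applying this remark to $\xi\mapsto z(\xi t)$ gives $t^jX_j\in\log A$ for all $t$. Applying it to $\xi\mapsto(1+\xi t)^jX_j$ gives $jtX_j\in\log A$ for all $t$. ∎

In particular, if $V=\exp\mathfrak v$ is exponential and $\mathfrak v$ is $\lambda$-invariant, then $V$ is generated by $V^\pm=\exp\mathfrak v^\pm$ and $V^0=\exp\mathfrak v^0$.

**Lemma 2.** *Let $\nu$ be a probability measure on the projective space of a representation. If $\nu$ is invariant under a unipotent flow, it is supported on the fixed points of that flow. If it is invariant under $s=ac$, it is supported on the fixed points of $\lambda$.*

*Proof.* The distance from $\exp(tX)y$, respectively $s^my$, to the fixed set tends to $0$ as $|t|\to\infty$, respectively $m\to\infty$. Integrate this distance and use invariance. ∎

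Call a closed subgroup $\Gamma\subset G$ *admissible* if its modular function extends to a continuous homomorphism $G\to\mathbb R_{>0}$. Equivalently, $G/\Gamma$ carries a nonzero Radon measure that each element of $G$ multiplies by a constant [B, VII §2]. Discrete subgroups are admissible. The next lemma extends [MT, Lemma 10.1].

**Lemma 3.** *Let $G$ be an algebraic group, $\Gamma$ a closed subgroup, and $\mu$ a probability measure on $G/\Gamma$. Suppose $\mu$ is invariant under a normal subgroup $Q$ of $G$ generated by unipotent elements. Put $\Sigma=\overline{Q\Gamma}$, and let $\bar\mu$ be the image of $\mu$ in $G/\Sigma$. Then $\Sigma/\Gamma$ has a $\Sigma$-invariant probability measure $m$, and*
$$\mu=\int gm\,d\bar\mu(g\Sigma).$$
*Hence $\mu$ and $\bar\mu$ have the same stabilizer in $G$. If $\Gamma$ is admissible, so is $\Sigma$.*

*Proof.* The group $\bar Q$ is unimodular, since it is topologically generated by torsion elements. Let $\nu$ be a $Q$-invariant probability measure on $\Sigma/\Gamma$. Lift it to $\Sigma$ by
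$$\nu^\#(f)=\iint f(h\gamma)\,d\gamma\,d\nu(h\Gamma),$$
where $d\gamma$ is a left Haar measure.

The measure $\nu^\#$ is left $\bar Q$-invariant. Since $\bar Q$ is normal and unimodular, it is also right $\bar Q$-invariant. Right translations by $\Gamma$ multiply it by constants, and by density so do right translations by $\Sigma$. Thus $\nu^\#$ is a character times a Haar measure. Left translations by $\Sigma$ therefore multiply $\nu$ by constants, which must equal $1$. So $\nu$ is the unique $\Sigma$-invariant probability measure.

The group $Q$ acts trivially on $G/\Sigma$, so almost all conditional measures of $\mu$ over $G/\Sigma$ are $Q$-invariant. Translating them to $\Sigma/\Gamma$ gives the formula.

Finally, the existence of $m$ shows that the modular functions of $\Sigma$ and $\Gamma$ agree on $\Gamma$. A continuous extension to $G$ of the latter thus agrees with the former on $Q\Gamma$, and hence on $\Sigma$. ∎

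Fix a frame and an exponential group $V=\exp\mathfrak v\subset N$. Let $\mathfrak n^j$ be the powers of the associative algebra $\mathfrak n=\operatorname{Lie}N$. Choose a subspace $\mathfrak c\subset\mathfrak n$ such that
$$\mathfrak n^j=(\mathfrak c\cap\mathfrak n^j)\oplus(\mathfrak v\cap\mathfrak n^j)\quad\text{for all } j\ge1 .$$
Let $\Delta(h)$ be the product of the leading principal minors of $h$ of sizes $\dim(E_1\oplus\dots\oplus E_j)$, for $j<r$. The *big cell* $N^-MN$ is the set $\{\Delta\ne0\}$.

**Lemma 4.** *Every $h$ in the big cell factors uniquely as*
$$h=u^-(h)\,\ell(h)\,u(h),\qquad u(h)=\exp(z(h))\,v(h),$$
*with $u^-(h)\in N^-$, $\ell(h)\in M$, $z(h)\in\mathfrak c$ and $v(h)\in V$. Put $\Psi(h)=h\,v(h)^{-1}$. Along any curve $h=\exp(tY)g$, with $Y\in\mathfrak n$ and $g$ in the big cell, the functions $\Delta^{n-1}$, $\Delta^{n-1}z$ and $\Delta^{n-1}\Psi$ are polynomials in $t$ of degree at most $D$.*

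*Proof.* Changing $z\in\mathfrak c$ and $X\in\mathfrak v$ by elements of $\mathfrak n^j$ changes $e^ze^X$ by their sum, modulo $\mathfrak n^{j+1}$. So $u=e^ze^X$ has a unique solution. It is found by starting from $z=X=0$ and repeatedly adding to $z$ and $X$ the two components of $u-e^ze^X$.

At every stage, $z$ and $X$ are polynomials in the entries of $u-1$ whose homogeneous part of degree $j$ has values in $\mathfrak n^j$. The same holds for $e^{-X}-1$. Hence $z$ and $v^{-1}$ have degree at most $n-1$ in the entries of $u$.

An $i\times i$ minor of $\exp(tY)g$ has degree at most $i(n-i)$ in $t$. Each nonconstant entry of $u(h)$ is a ratio of two minors of the same size, and the denominator is one of the factors of $\Delta$. So $\Delta$ and $\Delta u$ have degree at most $\sum_ii(n-i)=(n^3-n)/6$. Since $h$ has degree at most $n-1$, the bounds follow. ∎

Both $\Psi$ and $\Delta$ are invariant under right multiplication by $V$.

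## 3. The drift

Let $G$ be an algebraic group and $\Gamma$ a closed subgroup. Fix a frame. Let $\mu$ be a probability measure on $G/\Gamma$ invariant under an exponential group $V\subset G\cap N$. Put
$$B_m=V\cap a^m\mathrm{GL}_n(\mathfrak o)a^{-m}=\exp\mathfrak b_m .$$
The $\mathfrak b_m$ are $\mathfrak o$-lattices in $\mathfrak v$, and $\pi^{-1}\mathfrak b_m\subset\mathfrak b_{m+1}\subset\pi^{-w}\mathfrak b_m$ for a constant $w$. The exponential carries Haar measure on $\mathfrak v$ to Haar measure on $V$.

By martingale convergence, for almost every $x$ the uniform measures on $B_mx$ converge to the $V$-ergodic component $\mu_x$. Call a compact set $\Omega$ *good* if this convergence is uniform on $\Omega$ and every $\mu_x$ with $x\in\Omega$ is an ergodic probability measure. Then $x\mapsto\mu_x$ is continuous on $\Omega$. By Egorov's theorem there are good sets of measure arbitrarily close to $1$.

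**Proposition 5.** *Let $\Omega$ be good. Suppose $g_i\to1$ in $G$, that $g_i\Omega\cap\Omega\neq\emptyset$, and that no $g_i$ is an element of $P$ normalizing $V$. After passing to a subsequence, there is $x\in\Omega$ for which one of the following holds.*

**(a)** *The Lie algebra $\mathfrak e(N\cap\operatorname{Stab}\mu_x)$ is strictly larger than $\mathfrak v$.*

**(b)** *There are $m_i\to\infty$ with*
$$a^{-m_i}g_ia^{m_i}\to\bar g\in N^-\setminus\{1\},\qquad \operatorname{Ad}(a^{-m_i})\mathfrak v\to\bar{\mathfrak v}.$$
*Moreover, for every $Y\in\bar{\mathfrak v}$ there are $Y_i\in\mathfrak v$ with the following property. Whenever $h=\exp(tY)\bar g$ lies in the big cell, we have $u(h)\in\exp\bar{\mathfrak v}$, and the limit*
$$\phi(t)=\lim_i\Psi(\exp(tY_i)g_i)$$
*exists, lies in $G\cap\ell(h)N$, normalizes $V$, and preserves $\mu_x$.*

*Proof.* Choose $x_i\in\Omega$ with $g_ix_i\in\Omega$. We may assume $x_i\to x$.

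*Step 1: the scale.* Let $m_i$ be the largest $m\ge0$ such that
$$a^{-m}g_ia^m\equiv1 \pmod\pi\qquad\text{and}\qquad\|z(bg_i)\|\le1\ \text{ for all } b\in B_m. \tag{1}$$
The first condition implies $|\Delta(bg_i)|=1$ on $B_m$, so the second makes sense. For fixed $m$, both hold when $i$ is large.

They cannot hold for arbitrarily large $m$ with $i$ fixed. Otherwise $g_i\in P$, and $b\mapsto z(bg_i)$ is a bounded polynomial on $V$. It is then constant, which gives $Vg_i\subset g_iV$, contrary to hypothesis. So $m_i$ is finite and tends to infinity.

A bar over an object with index $i$ will mean its conjugate by $a^{-m_i}$. Choose linear isomorphisms $\iota_i:k^d\to\mathfrak v$ with $\iota_i(\mathfrak o^d)=\mathfrak b_{m_i}$. The maps $\bar\iota_i$ are isometric. Passing to a subsequence, we have $\bar\iota_i\to\bar\iota$ and $\bar g_i\to\bar g$. Since $g_i\to1$, we have $\bar g\in N^-$. Put $\bar{\mathfrak v}=\bar\iota(k^d)$, and for $y\in k^d$ put
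$$b_i(y)=\exp(\iota_iy),\qquad h(y)=\exp(\bar\iota y)\bar g .$$
Let $\mathcal D=\{y:\Delta(h(y))\ne0\}$.

*Step 2: the limit map.* Let $z_i(y)$, $v_i(y)$, $\phi_i(y)$ be the values of $z$, $v$, $\Psi$ at $b_i(y)g_i$. Thus
$$b_i(y)g_i=\phi_i(y)v_i(y). \tag{2}$$
The functions $\Delta$ and $\ell$ are invariant under conjugation by $a$. By Lemma 4, $\Delta(b_i(y)g_i)^{n-1}z_i(y)$ is a polynomial in $y$ of degree at most $D$. By (1), it is bounded by $1$ on $\mathfrak o^d$. So, along a subsequence, $z_i$ converges locally uniformly on $\mathcal D$ to a rational map $z_\infty$.

Conjugation by $a^{m_i}$ contracts $N^-$, so $u^-(b_i(y)g_i)\to1$. Hence, locally uniformly on $\mathcal D$,
$$\phi_i(y)\to\phi(y):=\ell(h(y))\exp z_\infty(y).$$
Also $\bar z_i\to0$, so $u(h(y))=\lim\bar v_i(y)$ lies in $\exp\bar{\mathfrak v}$.

Fix $v\in V$. Since $a^{-m_i}va^{m_i}\to1$, we have
$$v\,b_i(y)=b_i(y'),\qquad y'-y\to0\ \text{ uniformly on compact sets}. \tag{3}$$
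By (2), $\phi_i(y')^{-1}v\phi_i(y)\in V$. In the limit, $\phi(y)$ normalizes $V$.

*Step 3: invariance.* Call a sequence of probability measures on $V$ *dominated* if, for some constant $C$, its $i$-th term is at most $C$ times the uniform measure on $B_{m_i+C}$. Apply such a sequence to points of $\Omega$ tending to $x$. Every resulting limit is a probability measure bounded by $C\mu_x$. If the limit is $V$-invariant, it equals $\mu_x$ by ergodicity.

Let $O\subset\mathcal D$ be a ball, and let $y$ be uniformly distributed in $O$. The laws of $b_i(y)$ are dominated. By (3), they are eventually invariant under any given element of $V$. So the law of $b_i(y)g_ix_i$ tends to $\mu_x$. The same holds for every smaller ball. Hence, by (2), the law of $v_i(y)x_i$ tends to
$$\nu_O=\frac1{|O|}\int_O\phi(y)^{-1}\mu_x\,dy .$$
This measure is $V$-invariant, because each $\phi(y)$ normalizes $V$.

We claim that the laws of $v_i(y)$ are also dominated. We have
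$$\bar v_i(y)=\exp(-\bar z_i(y))\,u(\bar b_i(y)\bar g_i).$$
These maps are uniformly bounded on $O$. The first factor tends to $1$, and its Lipschitz constant on $O$ tends to $0$. The second factor is uniformly bi-Lipschitz on $O$, because the rational map $b\mapsto u(b\bar g_i)$ of $N$ has inverse $b\mapsto u(b\bar g_i^{-1})$, and all denominators involved stay away from zero.

So the maps $y\mapsto\iota_i^{-1}\log v_i(y)$ from $O$ to $k^d$ are uniformly bounded and uniformly bi-Lipschitz. This proves the claim, and therefore $\nu_O=\mu_x$. Shrinking $O$ shows that $\phi(y)$ preserves $\mu_x$ for every $y\in\mathcal D$.

*Step 4: the alternatives.* If $\bar g\ne1$, then (b) holds, with $Y_i=\iota_iy$ for $Y=\bar\iota y$.

Suppose $\bar g=1$. Then $\Delta(h(y))=1$ and $\ell(h(y))=1$. So $\phi=\exp z_\infty$, where $z_\infty$ is a polynomial of degree at most $D$ vanishing at $0$. For large $i$, the first condition in (1) still holds at $m_i+1$, so the second fails there. Hence $z_\infty$ is not identically zero on $\pi^{-w}\mathfrak o^d$. Its values lie in $\mathfrak c$. Lemma 1, applied to a line through $0$, gives (a). ∎

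## 4. A hyperbolic element preserving the measure

Call a measure $\mu$ on $G/\Gamma$ *Zariski dense* if it has the following property. For every set $\Omega$ of positive measure and every Zariski closed $\mathcal Y\subsetneq G$, there are $g_i\in G\setminus\mathcal Y$ with $g_i\to1$ and $g_i\Omega\cap\Omega\ne\emptyset$.

In Sections 4 and 5 we assume:

**(S)** $G$ is a connected algebraic group and $\Gamma$ is an admissible closed subgroup. The probability measure $\mu$ on $G/\Gamma$ is Zariski dense, and is invariant and ergodic under an exponential group $U\subset G$.

Let $\Lambda$ be the stabilizer of $\mu$ in $G$. Let $V=\exp\mathfrak v$ be a maximal exponential subgroup of $\Lambda$ containing $U$. Then $V$ acts ergodically. Maximality has the following consequence.

**(M)** Let $\psi:k\to\Lambda$ be a polynomial of degree at most $D$ with $\psi(0)=1$. If $V$ and $\psi(k)$ generate a group of unipotent matrices, then $\psi(k)\subset V$.

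Indeed, $\log\psi$ has degree at most $(n-1)D<p$, so Lemma 1 applies.

**Proposition 6.** *If $V$ is not normal in $G$, there is $s\in\Lambda$ normalizing $V$ such that:*

1. *$s$ has an eigenvalue of absolute value greater than $1$;*
2. *every continuous homomorphism $G\to\mathbb R_{>0}$ is trivial at $s$;*
3. *all eigenvalues of $s$ on the space of $V$-fixed vectors in $\bigwedge\mathfrak{gl}_n$ have absolute value at least $1$.*

*Proof. Step 1: a drift curve that leaves $V$.* Let $\mathcal F_j\subset k^n$ be the common kernel of all products of $j$ elements of $\mathfrak v$. Choose a frame with $\mathcal F_j=E_1\oplus\dots\oplus E_j$ and $w_j=-j$. Then $V\subset N$, and the normalizer of $V$ lies in $P$.

By Zariski density, Proposition 5 applies to a sequence $g_i$ outside that normalizer. Here $\mu_x=\mu$, so maximality excludes (a). We show that in (b), $\ell(\bar v\bar g)$ is not identically $1$ for $\bar v\in\exp\bar{\mathfrak v}$.

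For $Y\in\mathfrak v$, let $Y^{(1)}$ be the part of $Y$ that maps each $E_j$ to $E_{j-1}$. It equals $\lim\pi^{-m}\operatorname{Ad}(a^{-m})Y$, so it lies in $\bar{\mathfrak v}$. By the definition of the flag, no nonzero vector of $E_j$ with $j\geq2$ is killed by all the $Y^{(1)}$.

Let $j$ be minimal such that $\bar g$ moves some $e\in E_j$. Write $\bar ge=e+e_{j+1}+\dots+e_l$, with $e_i\in E_i$ and $e_l\ne0$. The matrix $\bar v\bar g$ preserves $\mathcal F_{j-1}$, so the $j$-th block of $\ell(\bar v\bar g)$ is the $(j,j)$ block of $\bar v\bar g$.

Suppose this block is always $1$. Then the $E_j$-component of $T\bar ge$ vanishes for all $T$ in the span of the matrices $\bar v-1$. This span is an associative algebra containing $\bar{\mathfrak v}$. Taking $T=Y_1^{(1)}\cdots Y_{l-j}^{(1)}$ with $Te_l\ne0$ gives a contradiction.

A suitable choice of $Y$ in (b) therefore gives a curve $\phi(t)\in\Lambda$, defined for all but finitely many $t\in k$. It normalizes $V$, satisfies $\phi(0)=1$, and is not contained in $V$. Let $R$ be the group generated by $V$ and the values of $\phi$.

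Since $\phi(t)$ is a limit of elements of $Vg_iV$, every element of $R$ has property 2. If $\xi$ is a $V$-fixed vector in a representation, then $\phi(t)\xi=\lim\exp(tY_i)g_i\xi$. This is a limit of polynomials of bounded degree, so
$$t\mapsto\phi(t)\xi\ \text{ is a polynomial}. \tag{4}$$

*Step 2: hyperbolic parts are central modulo $V$.* Let $\sigma\in R$. Pass to a power, and write $\sigma=a_\sigma c_\sigma$ in its own frame, with cocharacter $\lambda_\sigma$. This cocharacter normalizes $V$, so it preserves the flag $(\mathcal F_j)$.

Choose a $\lambda_\sigma$-invariant splitting of that flag and a $\lambda_\sigma$-invariant complement $\mathfrak c'$. Let $M'$, $\Delta'$, $\Psi'$ be the resulting objects of Lemma 4. The closed set $\mathcal S=M'\exp\mathfrak c'$ is normalized by $\lambda_\sigma$ and meets $V$ only in $1$. Put
$$\phi'(t)=\Psi'(\phi(t))=\lim_i\Psi'(\exp(tY_i)g_i)\ \in\ \mathcal S\cap\phi(t)V .$$
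By Lemma 4, $\phi'(t)=A(t)/\delta(t)$, where $\delta(t)=\Delta'(\phi(t))^{n-1}$ and $A(t)$ are polynomials of degree at most $D$. Both equal $1$ at $t=0$.

We claim that $\phi'$ commutes with $\lambda_\sigma$. If not, some nonconstant coefficient of $A$ has a nonzero component of nonzero weight. Replacing $\sigma$ by $\sigma^{-1}$ if necessary, we may take this weight positive.

Choose $\tau_m\in\pi^{\mathbb Z}$ of largest absolute value such that all coefficients of $a_\sigma^mA(\tau_mt)a_\sigma^{-m}$ have norm at most $1$. Then $\tau_m\to0$, and some nonconstant coefficient has norm at least $|\pi|^D$. Along a subsequence with $c_\sigma^m\to1$, we obtain a nonconstant polynomial
$$\psi(t)=\lim_m a_\sigma^m\phi'(\tau_mt)a_\sigma^{-m}=\lim_m\sigma^m\phi'(\tau_mt)\sigma^{-m}$$
of degree at most $D$, with $\psi(0)=1$.

The values of $\psi$ lie in $\mathcal S\cap\Lambda$ and normalize $V$. Also $\psi-1$ has only components of positive weight, so $\psi(k)$ generates a group of unipotent matrices. Every element of the group generated by $V$ and $\psi(k)$ thus has order a power of $p$. By (M), $\psi(k)\subset V\cap\mathcal S=\{1\}$. This contradiction proves the claim.

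Let $E$ be an irreducible $R$-subquotient of a representation of $\mathrm{GL}_n$. The normal unipotent subgroup $V$ acts trivially on $E$. The cocharacter $\lambda_\sigma$ acts on $E$, and by the claim it commutes with $R$ there. So it has a single weight on $E$. Consequently, for every $\sigma\in R$,
$$\text{all eigenvalues of $\sigma$ on $E$ have absolute value }|\det{}_E\,\sigma|^{1/\dim E}. \tag{5}$$

*Step 3: the choice of $s$.* Take an $R$-composition series of $k^n$ refining $(\mathcal F_j)$. By (4), applied to top exterior powers, the determinant of $\phi(t)$ on each term of the series is a polynomial with value $1$ at $0$.

Suppose all these polynomials are constant. Then $\Delta(\phi(t))=1$, so by Lemma 4 $\phi$ is a polynomial of degree at most $D$, with determinant $1$. By (5), all eigenvalues of all elements of $R$ have absolute value $1$. For $v\in V$, consider the word
$$v\,\phi(t_1)^{\pm1}\cdots\phi(t_l)^{\pm1}.$$
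The coefficients of its characteristic polynomial are bounded polynomials in $t_1,\dots,t_l$, so they are constant. Setting all $t_i=0$ shows that the word is unipotent. Thus $R$ consists of unipotent matrices, and (M) gives $\phi(k)\subset V$. This contradicts Step 1.

So one of these determinants is nonconstant, and $s=\phi(t)$ has property 1 when $|t|$ is large.

Finally, let $E$ be a composition factor of the space of $V$-fixed vectors in $\bigwedge\mathfrak{gl}_n$. By (4), $\det_E\phi(t)$ is a polynomial with value $1$ at $0$. It therefore has absolute value at least $1$ when $|t|$ is large. By (5), property 3 holds for large $|t|$. ∎

## 5. Invariance under both horospherical subgroups

Take $s$ as in Proposition 6. Replace it by a positive power, and work in its frame, so that $s=ac$. The symbols $M,N,N^-,P$ now refer to this frame. Note that $a,c\in G$ and that $\mathfrak v$ is $\lambda$-invariant.

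**Proposition 7.** *The groups $G\cap N$ and $G\cap N^-$ lie in $\Lambda$, and $G\not\subset M$.*

*Proof.* If $G\subset M$, then each $|\det_{E_j}|$ is a continuous homomorphism on $G$. This contradicts properties 1 and 2.

Put $\mathfrak w=\mathfrak e(\Lambda\cap N)$ and $W=\exp\mathfrak w$. The group $W$ contains $V^+$ and is normalized by $s$, $\lambda$ and $V^0$. Let $\mu_x$ denote the $W$-ergodic components of $\mu$.

*Step 1: the components have no extra invariance in $N$.* Put $\mathfrak w(x)=\mathfrak e(N\cap\operatorname{Stab}\mu_x)$. Invariance of a measure under the exponential of a subspace is a closed condition on the pair. So $\mathfrak w(\cdot)$ is a measurable map to the Grassmannian of $\mathfrak n$.

This map is $W$-invariant, and it is equivariant under $s$ and $V^0$. By Lemma 2, almost every $\mathfrak w(x)$ is fixed by $V^0$ and $\lambda$. Hence the map is $V^0$-invariant, and $\mathfrak w(s^mx)=\operatorname{Ad}(c^m)\mathfrak w(x)$.

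Let $f(x)$ be a continuous function of $\mathfrak w(x)$, and let $m\to\infty$ with $c^m\to1$. Then $f\circ s^m\to f$ in $L^2(\mu)$. For $v\in V^-$, Mautner's argument gives
$$\|f\circ v-f\|_2=\lim_m\|f\circ(s^mv)-f\circ s^m\|_2=\lim_m\|f\circ(s^mvs^{-m})-f\|_2=0 .$$
So $\mathfrak w(\cdot)$ is $V$-invariant, and hence almost everywhere constant. The exponential of this constant preserves $\mu$. Therefore $\mathfrak w(x)=\mathfrak w$ almost everywhere.

From now on, good sets are good for $W$ and lie in the set where $\mathfrak w(x)=\mathfrak w$. Alternative (a) of Proposition 5, applied to $W$, is then impossible.

*Step 2: the possible displacements.* Let $\mathcal Z$ be the Zariski closure of the irreducible set $N^-MW$, and put
$$F=\{g\in G:\mathcal Zg=\mathcal Z\},\qquad F^-=F\cap N^- .$$
The algebraic group $F$ contains $s$, $V^0$ and $W$. Since $\mathcal Z\cap N=W$, we have $F\cap N=W$. We claim:

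**(T)** Let $\Omega$ be good. Suppose $g_i\to1$ in $G$ and $g_i\Omega\cap\Omega\ne\emptyset$. If $l_i\ge0$ and $a^{-l_i}g_ia^{l_i}\to g$, then $g\in F^-$. The same holds with $s$ in place of $a$.

Indeed, $g\in N^-$, and we may assume $g\ne1$. Then $g_i\notin P$ for large $i$, and Proposition 5(b) applies with $\bar{\mathfrak v}=\mathfrak w$. It gives $W\bar g\subset\mathcal Z$. Hence $\mathcal Z\bar g\subset\mathcal Z$, and so $\bar g\in F^-$. Since $g$ and $\bar g$ are both nontrivial, $l_i-m_i$ is bounded. Thus $g$ is conjugate to $\bar g$ by a power of $a$. The statement for $s$ follows because $c$ lies in a compact group normalizing $F^-$.

Apply (T) to $g_i=s^ivs^{-i}$ with $v\in V^-$. These elements preserve $\mu$, so the hypothesis holds as soon as $\mu(\Omega)>1/2$. We get $V^-\subset F$, and therefore $V\subset F$.

Let $\mathfrak f=\operatorname{Lie}F$, and put
$$\alpha=|\det\operatorname{Ad}(s)|_{\mathfrak w}|,\qquad\beta=|\det\operatorname{Ad}(s^{-1})|_{\mathfrak f^-}| .$$
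The top exterior power of $\mathfrak f$ is fixed by $V$. By (F), $\mathfrak f^+=\mathfrak w$, so $s$ acts on this line with absolute value $\alpha/\beta$. Property 3 gives
$$\beta\le\alpha. \tag{6}$$

*Step 3: $F^-$ preserves $\mu$.* Let $d\gamma$ be a left Haar measure on $\Gamma$. By admissibility, there is a continuous homomorphism $\chi:G\to\mathbb R_{>0}$ such that $\chi(\gamma)d\gamma$ is right invariant. Define a Radon measure on $G$ by
$$\tilde\mu(f)=\iint f(h\gamma)\chi(h\gamma)\,d\gamma\,d\mu(h\Gamma).$$
It is right $\Gamma$-invariant. It is left invariant under $W$ and, by property 2, under $s$. For $x=h\Gamma$, put $\tilde\mu_x(E)=\tilde\mu(Eh)$.

Let $C\subset G$ be a compact open subgroup. The image of $\tilde\mu_x|_C$ under $g\mapsto gx$ is proportional to $\mu|_{Cx}$. Choose $x$ with law $\mu$, and then $g\in C$ with law proportional to $\tilde\mu_x|_C$. It follows that $gx$ also has law $\mu$.

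For an open subgroup $C'\subset C$, let $\rho_x$ be the law of the coset $C'g$ given $x$. Since $\tilde\mu_{gx}(C')=\tilde\mu_x(C'g)$, the Shannon entropy satisfies
$$\int \mathrm H(\rho_x)\,d\mu=\int\log\frac{\tilde\mu_x(C)}{\tilde\mu_x(C')}\,d\mu\le\log[C:C']. \tag{7}$$

Let $G_0=G\cap\mathrm{GL}_n(\mathfrak o)$, and let $G_j$ be its congruence subgroup modulo $\pi^j$. For $j,l\ge1$, put
$$C=G_0\cap s^{-j}G_js^j,\qquad C''=s^lCs^{-l},\qquad C'=C\cap C'' .$$
Explicitly, $C$ consists of the $g\in G$ for which the entries of $g-1$ of weight $w$ lie in $\mathfrak o$ when $w<0$, and in $\pi^{j(1+w)}\mathfrak o$ when $w\ge0$. This description gives four facts.

- We have $C'=C\cap a^lG_0a^{-l}$, so $[C:C']$ is bounded in terms of $l$.
- The group $F_0=F^-\cap G_0$ lies in $C$, and $[F_0:F_0\cap C']=\beta^l$.
- We have $[W\cap C'':W\cap C']=\alpha^l$.
- The groups $C'$ shrink to $\{1\}$ as $j,l\to\infty$.

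By $W$-invariance, $\tilde\mu_x(C'')\ge\alpha^l\tilde\mu_x(C')$. By $s$-invariance, $\tilde\mu_x(C'')=\tilde\mu_{s^{-l}x}(C)$. So $\log(\tilde\mu_x(C)/\tilde\mu_x(C''))$ is a coboundary. It is integrable by (7), applied to $C'\subset C$ and to $C'\subset C''$, and therefore has integral zero. Hence
$$\int \mathrm H(\rho_x)\,d\mu\ge l\log\alpha. \tag{8}$$

Fix $l$ and a good set $\Omega$. With probability at least $1-2\mu(\Omega^c)$, both $s^jx$ and $s^jgx$ lie in $\Omega$. These two points differ by $s^jgs^{-j}\in G_j$. By (T), every limit of such elements $g$ as $j\to\infty$ lies in $F_0$. So for large $j$, all such $g$ lie in $C'F_0$.

Since $\mu(\Omega)$ can be arbitrarily close to $1$, the mean mass of $\rho_x$ outside the $\beta^l$ cosets in $C'F_0$ tends to $0$ as $j\to\infty$. The total number of cosets is bounded. Among distributions on $\beta^l$ points, only the uniform one has entropy at least $l\log\beta$. So (6) and (8) force $\rho_x$ to approach, in mean total variation, the uniform distribution on these cosets.

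Let $f\in C_c(G/\Gamma)$. In the identity $\int f\,d\mu=\mathbb E f(gx)$, let $j\to\infty$ and then $l\to\infty$. Uniform continuity gives
$$\int f\,d\mu=\int\!\!\int_{F_0}f(hx)\,dh\,d\mu(x),$$
where $dh$ is the Haar probability measure on $F_0$. Thus $F_0\subset\Lambda$. Conjugating by powers of $s$ gives $F^-\subset\Lambda$.

*Step 4: $F^-=G\cap N^-$.* Suppose not. Let $\mathcal Y$ be the Zariski closure of $F^-P$. Since $\mathcal Y\cap N^-=F^-$, the set $\mathcal Y$ does not contain $G$.

Let $\mathfrak t$ be a $\lambda$-invariant complement to $\mathfrak f^-$ in $\operatorname{Lie}N^-$, and put $T=1+\mathfrak t\subset N^-$. Multiplication $F^-\times T\times P\to\mathrm{GL}_n(k)$ is an analytic isomorphism near the identity. Conjugating by powers of $a$ then shows that $T\cap F^-=\{1\}$.

Fix a good set $\Omega$ with $\mu(\Omega)>1/2$, and let $A$ be a small compact open subgroup of $F^-$. Consider the points $x$ such that $fx\in\Omega$ for more than half of all $f\in A$. By Step 3, they form a set of positive measure. By Zariski density, this set contains two points $x$ and $gx$ with $g\notin\mathcal Y$ and $g$ arbitrarily close to $1$. For $f\in A$, write
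$$gf^{-1}=\theta(f)^{-1}\tau(f)\,q(f),\qquad\theta(f)\in F^-,\quad\tau(f)\in T,\quad q(f)\in P .$$

The map $\theta$ depends analytically on $g$, and it is the identity when $g=1$. For $g$ close to $1$, it is therefore an isometry of each ball in a fixed finite partition of $A$ into coordinate balls. So it is a bijection of $A$ preserving Haar measure.

If $\tau(f)=1$, then $gf^{-1}\in\mathcal Y$. This Zariski closed condition on $f$ fails at $f=1$, so it holds only on a null subset of the connected group $F^-$.

Hence some $f\in A$ satisfies $\tau(f)\ne1$, $fx\in\Omega$ and $\theta(f)gx\in\Omega$. These two points differ by $\tau(f)q(f)\in G$. Shrinking $A$, we obtain elements $g_i=\tau_iq_i$ of $G$ with $g_i\Omega\cap\Omega\ne\emptyset$, where $\tau_i\in T\setminus\{1\}$ and $q_i\in P$ both tend to $1$.

Choose $l_i\to\infty$ so that, along a subsequence, $a^{-l_i}\tau_ia^{l_i}\to\tau\in T\setminus\{1\}$. Then $a^{-l_i}g_ia^{l_i}\to\tau$, and (T) gives $\tau\in F^-$. This is a contradiction.

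*Step 5: $W=G\cap N$.* By property 2, $|\det\operatorname{Ad}(s)|_{\mathfrak g}|=1$. By Step 4, $\mathfrak g^-=\mathfrak f^-$. Hence
$$|\det\operatorname{Ad}(s)|_{\mathfrak g^+}|=\beta\le\alpha .$$
Since $\mathfrak w\subset\mathfrak g^+$ and $s$ expands $\mathfrak g^+$, this forces $\mathfrak w=\mathfrak g^+$. The group $G\cap N$ is connected, so it equals $W$. ∎

## 6. Measure classification

**Theorem 8.** *Under hypothesis (S), $\mu$ is invariant under every $G$-conjugate of $U$.*

*Proof.* We use induction on $\dim G$. If $V$ is normal in $G$, there is nothing to prove.

Otherwise, apply Proposition 7. Let $Q\subset\Lambda$ be the group generated by $G\cap N^-$ and $G\cap N$, and put $Z=G\cap M$. Then $Z$ is connected, has smaller dimension than $G$, and normalizes $Q$. By (F), the group $QZ$ contains a nonempty Zariski open subset of $G$. So $G=QZ$, and $Q$ is normal.

Let $\Sigma=\overline{Q\Gamma}$, and let $\bar\mu$ be the image of $\mu$ in
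$$G/\Sigma\cong Z/(Z\cap\Sigma).$$
The group $Q$ acts trivially on this space. We verify (S) for $Z$, $Z\cap\Sigma$, $V^0$ and $\bar\mu$.

- By Lemma 3, $G/\Sigma$ carries a nonzero Radon measure that $G$, and hence $Z$, multiplies by constants. So $Z\cap\Sigma$ is admissible in $Z$.
- Since $V\subset QV^0$, the measure $\bar\mu$ is $V^0$-ergodic.
- Let $\mathcal Y\subsetneq Z$ be Zariski closed. The set $(G\cap N^-)(Z\setminus\mathcal Y)(G\cap N)$ is nonempty and Zariski open in $G$. An element of it close to $1$ acts on $G/\Sigma$ like its middle factor, which is also close to $1$. So $\bar\mu$ is Zariski dense.

By induction, $\bar\mu$ is invariant under all $Z$-conjugates of $V^0$. It is therefore invariant under all $G$-conjugates of $V$. By Lemma 3, so is $\mu$. ∎

The next lemma lets us pass from exponential groups to all groups generated by flows.

**Lemma 9.** *If $H$ is generated by flows, it has an exponential subgroup $V$ whose $H$-conjugates generate a dense subgroup of $H$.*

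*Proof.* Take $V=\exp\mathfrak v\subset H$ of maximal dimension. Let $H_1$ be the closed group generated by its $H$-conjugates, and let $\exp(kX)\subset H$ be a flow.

As $|t|\to\infty$, the subspaces $\operatorname{Ad}(\exp tX)\mathfrak v$ converge to a Lie algebra $\mathfrak v_\infty$ of nilpotent matrices. It is normalized by the flow, and $\exp\mathfrak v_\infty\subset H_1$. The group $\exp(kX)\exp\mathfrak v_\infty$ consists of unipotent matrices. By Lemma 1 and maximality of the dimension, $X\in\mathfrak v_\infty$. Hence $H_1=H$. ∎

**Proof of Theorem A.** *Reduction to a Zariski dense measure.* We follow [MT, Prop. 3.2]. Lift $\mu$ to a right $\Gamma$-invariant Radon measure $\tilde\mu$ on $\mathrm{GL}_n(k)$. Consider the minimal Zariski closed sets of positive measure. They are irreducible and meet each other in null sets, so there are countably many of them. Fix one, $\mathcal Y$.

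In each flow of $H$, the stabilizer of $\mathcal Y$ is Zariski closed and has countable index, so it is the whole flow. Thus $H\mathcal Y=\mathcal Y$. By ergodicity, $\mathcal Y\Gamma/\Gamma$ has full measure.

Let $\Gamma_0=\{\gamma\in\Gamma:\mathcal Y\gamma=\mathcal Y\}$, and let $J$ be its Zariski closure. Then $\mathcal YJ=\mathcal Y$. The map $\mathcal Y/\Gamma_0\to\mathrm{GL}_n(k)/\Gamma$ is injective off a null set. So $\mu$ lifts to an $H$-ergodic probability measure $\mu_0$ on $\mathcal Y/\Gamma_0$.

By Chevalley's theorem, Lemma 2 and ergodicity, the image of $\mu_0$ in $\mathrm{GL}_n(k)/J$ is a point mass. Minimality gives $\mathcal Y=hJ$ for some $h$. In particular, $J$ is connected and $\Gamma_0=J\cap\Gamma$.

Translating by $h^{-1}$, we may assume that $H\subset J$ and that $\mu_0$ is a measure on $J/\Gamma_0$. Its lift to $J$ vanishes on proper Zariski closed sets. So $\mu_0$ is Zariski dense: given $\Omega$ of positive measure, use small neighborhoods of a point of $\Omega$ in the support of $\mu_0|_\Omega$.

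*The case of exponential $H$.* By Theorem 8, $\mu_0$ is invariant under the normal subgroup $L$ of $J$ generated by $H$. Put $\Sigma=\overline{L\Gamma_0}$. The group $H$ acts trivially on $J/\Sigma$, so the image of $\mu_0$ there is a point mass. Lemma 3 gives the theorem, after multiplying $h$ by an element of $J$.

*The general case.* Take $V$ as in Lemma 9. Since $\Sigma(V,J)=\Sigma(H,J)$, it suffices to show that $\mu_0$ is $V$-ergodic.

The entries of $\Gamma_0$ lie in a countable field. So only countably many groups $J'$ are Zariski closures of subgroups of $\Gamma_0$. For each of them, the Zariski closed set
$$S(J')=\{g\in J:g^{-1}Vg\subset J'\}$$
is either null or all of $J$.

By the exponential case, almost every $V$-ergodic component of $\mu_0$ is carried by the image of a coset $gJ'\subset S(J')$. It is invariant under all conjugates of $V$ by $gJ'g^{-1}$. For almost every component we must have $S(J')=J$.

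Then $gJ'g^{-1}$ contains every $J$-conjugate of $V$, so it contains $H$. The component is therefore invariant under all $H$-conjugates of $V$, and hence under $H$. Since $\mu_0$ is $H$-ergodic, almost all components equal $\mu_0$. ∎

## 7. Equidistribution and orbit closures

Now let $\Gamma$ have finite index in $\mathrm{SL}_n(\mathcal O)$. We use two known facts about polynomial maps $f$ on $k^d$ of bounded degree [KT, Gh].

**(P)** There are $C,\kappa>0$, depending only on $d$ and the degree, such that for nonzero vector-valued $f$ and every weighted sup norm,
$$\big|\{y\in\mathfrak o^d:\|f(y)\|\le\varepsilon\sup\nolimits_{\mathfrak o^d}\|f\|\}\big|\le C\varepsilon^\kappa .$$

**(N)** Given $x\in\mathrm{SL}_n(k)/\Gamma$ and $\varepsilon>0$, there is a compact set $X_0$ such that
$$\big|\{y\in\mathfrak o^d:f(y)x\notin X_0\}\big|\le\varepsilon$$
for every such $f$ with values in $\mathrm{SL}_n(k)$ and $f(0)=1$.

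For polynomial rings $\mathcal O$, (N) is a case of quantitative nondivergence. For general $\mathcal O$, choose a nonconstant $\theta\in\mathcal O$, view $\mathcal O^n$ as an $\mathbb F_p[\theta]$-lattice, and use Mahler's compactness criterion.

Conjugating $H$, we may assume $x=\Gamma$. Unipotent groups fix the vectors of any line they preserve. So, by Chevalley's theorem over $K$, the group $J$ is the common stabilizer of all $K$-rational $H$-fixed vectors in $K$-representations of $\mathrm{SL}_n$. Finitely many such vectors suffice.

The $\Gamma$-orbit of a $K$-rational vector is closed and discrete. Hence $Jx$ is closed. We identify it with $J/\Gamma_J$, where $\Gamma_J=J\cap\Gamma$.

**Proof of Theorems B and C for exponential $H$.** Let $\nu$ be a limit of the uniform measures on $B_mx$. By (N), it is a probability measure on $J/\Gamma_J$. It is $H$-invariant.

*Claim.* Let $J'$ be the Zariski closure of a subgroup of $\Gamma_J$. If the image of $\{h\in J:h^{-1}Hh\subset J'\}$ has positive $\nu$-measure, then $J'=J$.

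Let $\mathrm{SL}_n$ act by conjugation on the space of polynomials on $\mathfrak{gl}_n$ of degree at most $e$. Let $I_H$ and $I_{J'}$ be the subspaces vanishing on $H$ and $J'$. Take $e$ large enough that $I_{J'}$ defines $J'$. Then $I_{J'}$ is $K$-rational, and $h^{-1}Hh\subset J'$ exactly when $hI_{J'}\subset I_H$.

For a $K$-rational subspace $I$, let $S(I)$ be the image of $\{h\in J:hI\subset I_H\}$ in $J/\Gamma_J$. Choose a maximal $K$-rational $I\supset I_{J'}$ with $\nu(S(I))>0$. Let $\xi$ be a $K$-rational generator of $\bigwedge^{\dim I}I$, and put $A=\bigwedge^{\dim I}I_H$. The subspace $A$ is $H$-invariant, and $hI\subset I_H$ exactly when $h\xi\in A$.

If $\gamma\xi\in A$ for some $\gamma\in\Gamma_J$, then $H$ lies in the $K$-group $\gamma J'\gamma^{-1}\subset J$, and so $J'=J$. Suppose, for a contradiction, that $\Gamma_J\xi\cap A=\emptyset$.

By maximality, $S(I+\gamma I)$ is null whenever $\gamma\in\Gamma_J$ and $\gamma I\ne I$. So for almost every $h\Gamma_J\in S(I)$, the nonempty set $h\Gamma_J\xi\cap A$ lies on one line. Its vectors all have the same norm, because $\Gamma_J\xi$ is closed and discrete. Choose a compact set $\Omega$ of such points, with $\nu(\Omega)>0$, on which this norm is at most some constant $R$.

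For small $\varepsilon,\delta>0$, define
$$\|v\|'=\max\Big(\frac{\varepsilon\|v\|}R,\ \frac{\operatorname{dist}(v,A)}\delta\Big),$$
using a basis adapted to $A$. Given $\varepsilon$, we can choose $\delta$ so small that:

- every vector of $\Gamma_J\xi$ has $\|v\|'>1$;
- for $h\Gamma_J\in\Omega$, every $v\in h\Gamma_J\xi$ with $\|v\|'\le1$ lies in $A$.

The first point follows from discreteness. If the second failed for all $\delta$, compactness and discreteness would give $h_i\to h$ over $\Omega$ and fixed $v,v'\in\Gamma_J\xi$ with $h_iv\notin A$, $h_iv'\in A$ and $hv,hv'\in A$. Then $v$ and $v'$ would be proportional, which is impossible.

Let $O$ be the open neighborhood of $\Omega$ obtained by applying a compact open subgroup of $J$ that preserves $\|\cdot\|'$. For $h\Gamma_J\in O$, the set $h\Gamma_J\xi$ has vectors with $\|v\|'\le1$, and all of them satisfy $\|v\|'\le\varepsilon$.

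Let $b\in B_m$ with $bx\in O$. Choose $v\in\Gamma_J\xi$ with $\|bv\|'\le\varepsilon$. The operator norms of $B_0$ for $\|\cdot\|'$ are bounded independently of $\varepsilon$ and $\delta$, since $A$ is $H$-invariant. So for small $\varepsilon$, the set $B_0bv$ lies in the unit ball. The set $B_mbv$ does not, since it contains $v$.

Let $j<m$ be maximal such that $B_jbv$ lies in the unit ball. Every $b'\in B_jb$ with $b'x\in O$ then satisfies $\|b'v\|'\le\varepsilon$. By (P) on $B_{j+1}b$ and the bound on the indices, such $b'$ form a proportion at most $C'\varepsilon^\kappa$ of $B_jb$. Here $C'$ does not depend on $\varepsilon$, $\delta$, $m$ or $b$.

The cosets $B_jb$ obtained in this way are nested or disjoint. Summing over the maximal ones shows that the proportion of $b\in B_m$ with $bx\in O$ is at most $C'\varepsilon^\kappa$. Hence $\nu(\Omega)\le\nu(O)\le C'\varepsilon^\kappa$. Letting $\varepsilon\to0$ gives a contradiction, and proves the claim.

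Now apply Theorem A, with the discrete group $\Gamma_J$, to the ergodic components of $\nu$. Only countably many groups $J'$ occur. By the claim, almost every component has $J'=J$. So $J$ is connected, $\Gamma_J$ is Zariski dense in $J$, and $\nu$ is invariant under every $J$-conjugate of $H$.

The measure $\nu$ is supported on the closed set $\Sigma x$. By Lemma 3, it is the $\Sigma$-invariant probability measure on that set. This proves Theorem C. It also gives $\overline{Hx}=\Sigma x$. ∎

**Proof of Theorem B in general.** Take $V$ as in Lemma 9. Let $\xi$ be a $K$-rational vector not fixed by $H$. The elements $h\in H$ for which $hVh^{-1}$ fixes $\xi$ form a proper Zariski closed subset of $H$. There are countably many such subsets.

Some product of flows $(t_1,\dots,t_l)\mapsto\exp(t_1X_1)\cdots\exp(t_lX_l)$ has Zariski dense image in $H$. Each of the subsets above pulls back to a null subset of $k^l$, so some $h\in H$ avoids them all.

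For this $h$, the groups $hVh^{-1}$ and $H$ determine the same group $J$. By Lemma 9, they also determine the same group $\Sigma$. The exponential case gives
$$\Sigma x=\overline{hVh^{-1}x}\subset\overline{Hx}\subset\Sigma x,$$
together with the remaining assertions. ∎

**Proof of Corollary D.** Let $H$ be the closed group generated by the unipotent radicals of the stabilizers in $\mathrm{SO}(\mathbf q)$ of isotropic lines. These radicals are exponential, and $H$ is Zariski dense in $\mathrm{SO}(\mathbf q)$. Apply Theorem B at $x=\Gamma$.

Since $p>n$, the $\mathrm{SO}(\mathbf q)$-module $\mathfrak{sl}_n/\mathfrak{so}(\mathbf q)$ is irreducible. So the connected group $J$ is either $\mathrm{SO}(\mathbf q)$ or $\mathrm{SL}_n(k)$.

In the first case, the quadratic forms invariant under $\Gamma_J$ are exactly the multiples of $\mathbf q$. They form a subspace defined over $K$, contrary to the hypothesis. So $J=\mathrm{SL}_n(k)$. The conjugates of $H$ generate this group, and therefore $H\Gamma$ is dense.

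Finally, $\mathbf q(\Gamma e_1)=\mathbf q(H\Gamma e_1)$ is dense in $\mathbf q(k^n\setminus\{0\})=k$. ∎
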